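\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Global solutions and scattering for gravity waves at the scaling regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider gravity waves on deep water in dimension $n\ge3$. The initial data has finite energy and is small in the scale invariant Besov space, but it is not localized. Ifrim, Pineau and Tataru recently proved global well-posedness for such data, assuming $1/12$ of a derivative more if $n=3$ and slightly more than critical regularity if $n=4$. Scattering was left open, and was not expected at this regularity.

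We prove that their solutions scatter, strongly in the norm of the data. We also reach the scaling regularity in all dimensions $n\geq 3$. Every small critical datum has a global solution which scatters, and every small free wave is a scattering state. On a dense $G_\delta$ set of critical data the solution is unique and depends continuously on the data, uniformly for all time.

The main new estimate is a global Strichartz bound without loss of derivatives. It holds for every weak solution which remains small in the critical norm.
\end{abstract}
\maketitle

\section{Introduction}

This article concerns the long time behavior of small gravity waves on an irrotational fluid of infinite depth. The fluid has dimension $n\ge 3$, and its surface has dimension $d=n-1$. No spatial decay is assumed beyond finite energy. Our starting point is the recent global result of Ifrim--Pineau--Tataru \cite{IPT}, which we strengthen in two ways:
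\begin{enumerate}[label=\roman*)]
\item We prove that the solutions scatter, in the strong topology and with no additional hypothesis.
\item We lower the regularity needed for global existence to the scaling threshold in dimensions $n=3,4$, and prove well-posedness there for generic data.
\end{enumerate}

\subsection{The nonlocalized data conjecture}
Ifrim and Tataru \cite{IT} conjectured that a quasilinear dispersive flow with cubic nonlinearity, in two or more dimensions, has global solutions \emph{which scatter} whenever the data is small in a Sobolev space. This was proved for Schr\"odinger flows in \cite{IT,IPT-ultra}. Gravity waves have no three wave resonances, so they are effectively cubic. For them \cite{IPT} proves the global existence part of the conjecture. Here we prove the scattering part.

\subsection{The equations, scaling and the good variable}
Let the surface be the graph of $\eta$, and let $\psi$ be the trace of the velocity potential on it. With gravity normalized to $1$, the equations are \cite{Zakharov,CS}
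\begin{equation}\label{WW}
\partial_t\eta=G(\eta)\psi,\qquad
\partial_t\psi=-\eta+\tfrac12B^2-\tfrac12|V|^2-BV\cdot\nabla\eta .
\end{equation}
Here $G(\eta)$ is the Dirichlet--Neumann operator, and the velocity traces $V,B$ are determined by
\begin{equation}\label{VB}
\nabla\psi=V+B\nabla\eta,\qquad G(\eta)\psi=B-V\cdot\nabla\eta .
\end{equation}
We identify $(\eta,\psi)$ with
\[
U=\eta+i\Lambda\psi,\qquad \Lambda=|D|^{\frac12},
\]
so that the linear flow is $e^{-it\Lambda}$. The energy $E=\frac12\int\eta^2+\psi G(\eta)\psi\,dx$ is comparable to $\|U\|_{L^2}^2$. The equations are invariant under the scaling
\begin{equation}\label{scaling}
U^{(\lambda)}(t,x)=\lambda U(\lambda^{-\frac12}t,\lambda^{-1}x),
\end{equation}
and the critical space is
\[
X=\dot B^{s_c}_{2,1}(\R^d),\qquad s_c=\tfrac d2+1 .
\]
The function $\psi$ is no smoother than $\eta$, so regularity must be measured using the good variable $\varphi$ of Alazard--M\'etivier \cite{AM}. We use its version from \cite{IPT}, recalled in \eqref{good} below, and set
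\[
v=\eta+i\Lambda\varphi .
\]
The space of initial data is
\[
\D_\epsilon=\{U\in L^2:\ \|v\|_X<\epsilon\},\qquad
\dist(U,U')=\|U-U'\|_{L^2}+\|v-v'\|_X .
\]
The energy is finite but need not be small.

\subsection{Earlier work}
Local well-posedness at low regularity was studied by Alazard--Burq--Zuily \cite{ABZ} and Ai \cite{Ai}. For small, smooth and localized data with $n=3$, global solutions were constructed by Germain--Masmoudi--Shatah \cite{GMS}, who also proved scattering, and by Wu \cite{Wu}. Zheng \cite{Zheng} weakened the localization, and obtained almost global solutions for smooth data without it. The closest result to ours is the following. Set
\[
Y=\dot H^{s_c+\frac1{12}}\quad(n=3),\qquad Y=\dot H^{s},\ \ s_c<s\le s_c+1\quad(n=4),\qquad Y=X\quad(n\ge5).
\]

\begin{theorem}[\cite{IPT}]\label{t:IPT}
For small $\epsilon$, the problem \eqref{WW} is globally well-posed for data $U_0\in\D_\epsilon$ with $v_0\in Y$.
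\end{theorem}

In this theorem rough solutions are unique as limits of smooth ones, and continuous dependence is proved on bounded time intervals. Scattering is not proved. In \cite[Remark 1.3]{IPT} it is described as unlikely at this regularity, because of the drift caused by $V$. A future result is anticipated there for data half a derivative above scaling.

\subsection{The new results}
We work with two classes of solutions.

\begin{definition}
(a) A \emph{small solution} of size $\epsilon$ is a distributional solution $U\in C_b(\R;H^{\frac12})$ of \eqref{WW} such that
\begin{equation}\label{small}
\|\eta(t)\|_{\dot B^{s_c}_{2,1}}+\|(V,B)(t)\|_{\dot B^{s_c-1/2}_{2,1}}\le\epsilon,\qquad t\in\R .
\end{equation}
(b) A datum is \emph{regular} if $v_0\in\dot H^{s_c+2}$, and the solution which Theorem~\ref{t:IPT} assigns to it is then called regular. A solution is \emph{admissible} if it is a limit of regular solutions in the metric $\sup_{t\in\R}\dist(U(t),U'(t))$.
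\end{definition}

We will see that the solutions in Theorem~\ref{t:IPT} are admissible. Fix any $L\ge3$. Our main result is as follows.

\begin{theorem}\label{t:main}
Let $n\ge3$, and let $\epsilon=\epsilon(n,L)$ be small enough.
\begin{enumerate}[label=(\alph*)]
\item Every $U_0\in\D_\epsilon$ is the datum of a global admissible solution.
\item Every admissible solution with datum in $\D_\epsilon$ conserves the energy and satisfies $v\in C(\R;X)$ and $\sup_t\|v(t)\|_X\lesssim\|v_0\|_X$. It scatters: there are $U_\pm\in L^2\cap X$, with $\|U_\pm\|_{L^2}^2=2E$, such that
\[
\lim_{t\to\pm\infty}\ \|U(t)-e^{-it\Lambda}U_\pm\|_{L^2}+\|v(t)-e^{-it\Lambda}U_\pm\|_X=0 .
\]
If $v_0\in\dot H^s$ with $s_c<s<s_c+L$, then $v(t)-e^{-it\Lambda}U_\pm\to0$ in $\dot H^s$ as well.
\item Every $U_+\in L^2$ which is small enough in $X$ is the scattering state of an admissible solution.
\end{enumerate}
\end{theorem}

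The next result concerns uniqueness and stability.

\begin{theorem}\label{t:generic}
There is a dense $G_\delta$ set $\mathcal R\subset\D_\epsilon$, containing all data with $v_0\in Y$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item For $U_0\in\mathcal R$ the admissible solution $U$ is unique. If $U^k$ are any admissible solutions with $U^k(0)\to U_0$ in $\D_\epsilon$, then
\[
\sup_{t\in\R}\dist(U^k(t),U(t))\to0,\qquad U^k_\pm\to U_\pm\ \text{ in }L^2\cap X .
\]
\item If $v_0\in Y$, then $U$ is the only small solution with this datum for which $v$ is bounded in $Y$ and stays sufficiently small in $X$.
\end{enumerate}
\end{theorem}

Both theorems rest on the following estimate, which does not depend on how the solution was constructed. Throughout the paper
\[
p=\tfrac94,\qquad q=18,\qquad \sigma=\tfrac1{10},\qquad s_0=\tfrac1p\big(d-\tfrac12\big)-\sigma .
\]

\begin{theorem}\label{t:Str}
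Let $n\ge3$, and let $U$ be a small solution of sufficiently small size. Then
\begin{equation}\label{Str-main}
\sup_\lambda\lambda^{-\sigma}\|U_\lambda\|_{L^p_tL^q_x(\R\times\R^d)}\lesssim\sup_\lambda\lambda^{s_0}\|U_\lambda\|_{L^\infty_tL^2_x}<\infty .
\end{equation}
The limits $U_\pm=\lim_{t\to\pm\infty}e^{it\Lambda}U(t)$ exist in $L^2$, and $\|U_\pm\|_{L^2}^2=2E$.
\end{theorem}

\begin{remark}
The bound \eqref{Str-main} uses as many derivatives as its linear counterpart. For $n=3$ the pair $(p,q)$ lies on the sharp Strichartz line, which the space-time Lebesgue bounds of \cite{IPT} do not reach.
\end{remark}

\begin{remark}
Theorems~\ref{t:main} and~\ref{t:generic} use the estimates of \cite{IPT} stated in Theorem~\ref{t:quoted} below. Theorem~\ref{t:Str} is independent of \cite{IPT}.
\end{remark}

\begin{remark}
For $n\ge5$ we have $\mathcal R=\D_\epsilon$. For $n=3,4$ we do not prove uniqueness for \emph{every} critical datum, and we prove no Lipschitz difference bounds at the critical regularity. These questions remain open.
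\end{remark}

\subsection{An outline of the paper}\

\emph{I. The normal form.} In Section~\ref{s:nf} we remove the quadratic terms by a constant coefficient normal form \cite{Shatah}, as in \cite{GMS,Zheng}. This transformation loses derivatives, and we never invert it.

\emph{II. Subdivision of time.} Let $S$ be the left side of \eqref{Str-main}. At frequency $\lambda$ the loss is harmless on intervals where a local version of $S$ is at most $\lambda^{-\gamma}$, with $\gamma=s_c-s_0$. There are about $(\lambda^\gamma S)^p$ such intervals. By the critical bound, each contributes only $\epsilon\lambda^{-\gamma}$. Their $\ell^p$ sum is therefore $\epsilon S$, which can be absorbed. This is done in Section~\ref{s:str}. Frequency dependent subdivisions of time go back to Bahouri--Chemin \cite{BC} and Tataru \cite{Tataru}. Here the subdivision is determined by the norm that is being estimated.

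\emph{III. Scattering.} In Section~\ref{s:scat} each dyadic piece is shown to converge. Once the energy bounds are known, a loss of derivatives does no harm at this stage; this principle is also used in \cite{IT,IPT-ultra}.

\emph{IV. Critical solutions.} Section~\ref{s:rough} proves a compactness property which is uniform in time, and deduces Theorems~\ref{t:main} and~\ref{t:generic}. The passage from compactness to generic well-posedness is a known scheme; see Galeati \cite{Galeati} for the Euler equations. The uniqueness proof adapts an argument for Lipschitz semigroups from conservation laws \cite{Bressan}.

\section{Notation and preliminaries}

We write $\|\cdot\|_r$ for the norm of $L^r(\R^d)$. The operator $P_{\le\mu}$ has symbol $\chi(\xi/\mu)$, where $0\le \chi\le1$ is smooth and radial, equals $1$ for $|\xi|\le1$, and vanishes for $|\xi|\ge2$. For dyadic $\lambda$ we set $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$ and $f_\lambda=P_\lambda f$, and similarly $f_{\le\lambda}$, $f_{>\lambda}$. The symbol of $\tilde P_\lambda$ equals $1$ on $\lambda/4\le|\xi|\le4\lambda$ and is supported in $\lambda/8\le|\xi|\le8\lambda$.

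\subsection{Linear estimates}
At unit frequency $e^{-it\Lambda}$ has $t^{-d/2}$ dispersive decay. Since $d\ge2$, it follows \cite{KT} that
\begin{equation}\label{Str-lin}
\|e^{-it\Lambda}f_\lambda\|_{L^a_tL^b_x}\lesssim\lambda^{(d-\frac12)/a}\|f_\lambda\|_2,\qquad \frac1a+\frac1b=\frac12,\quad 2<a\le\infty .
\end{equation}
The inhomogeneous estimate holds for any two such pairs.

\subsection{The Dirichlet--Neumann operator}
The change of variable $z\mapsto z-\eta(x)$ turns the Dirichlet integral into $\int A(\nabla\eta)\nabla w\cdot\nabla w$ on a half-space, with $A$ uniformly elliptic. Thus $G(\eta)$ is symmetric and $\la f,G(\eta)f\ra\approx\|f\|^2_{\dot H^{1/2}}$. If $w$ is the flattened harmonic extension of $f$ for $\eta$, the energy estimate gives
\[
\|(G(\eta')-G(\eta))f\|_{\dot H^{-1/2}}\lesssim\|(A(\nabla\eta')-A(\nabla\eta))\nabla w\|_{L^2}.
\]
By dominated convergence, if $\nabla\eta^k\to\nabla\eta$ in $L^2_{loc}$ with uniformly bounded slopes, then
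\begin{equation}\label{G-conv}
G(\eta^k)f\to G(\eta)f\ \text{ in }\dot H^{-\frac12}\qquad\text{for each }f\in\dot H^{\frac12}.
\end{equation}

\subsection{The estimates of Ifrim--Pineau--Tataru}
The good variable of \cite[\S8.3]{IPT} is
\begin{equation}\label{good}
\varphi=\psi-\int_0^\infty B^l_\mu\,S_\mu\eta\,\frac{d\mu}\mu,\qquad
B^l_\mu=P_{\le\kappa_2\mu}B(P_{\le\kappa_1\mu}\eta,P_{\le\kappa_1\mu}\psi),
\end{equation}
where $S_\mu=\mu\partial_\mu P_{\le\mu}$ and $\kappa_1\ll\kappa_2\ll1$ are fixed. For a small universal $\delta>0$ define the frequency envelope
\[
c_\lambda[v]=\sum_\mu\min\{(\lambda/\mu)^\delta,(\mu/\lambda)^L\}\,\mu^{s_c}\|v_\mu\|_2 .
\]
The map $v\mapsto c[v]$ is Lipschitz from $X$ to $\ell^1$. Also, $\|\lambda^{s-s_c}c_\lambda[v]\|_{\ell^2}\lesssim\|v\|_{\dot H^s}$ for $s_c<s<s_c+L$.

The next statement collects Theorems 6 and 8, Propositions 8.17 and 9.1, and Lemma 19.2 of \cite{IPT}; for $n\ge4$ see Section 20 there.

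\begin{theorem}[\cite{IPT}]\label{t:quoted}
There is $\epsilon_0=\epsilon_0(n,L)>0$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item A regular datum in $\D_{\epsilon_0}$ has a global solution, which conserves the energy and satisfies
\begin{equation}\label{env}
\lambda^{s_c}\|v_\lambda(t)\|_2+\lambda^{s_c-\frac12}\|(V,B)_\lambda(t)\|_2\lesssim c_\lambda[v_0],\qquad t\in\R .
\end{equation}
\item If $U_0\in\D_{\epsilon_0}$ and $v_0\in Y$, the solutions with data $P_{\le k}U_0$ converge locally in time as $k\to\infty$. The limits $\mathcal S(t)U_0$ form a flow, and any two trajectories satisfy
\begin{equation}\label{Lip}
\|v(t)-v'(t)\|_2\le K\|v(0)-v'(0)\|_2,\qquad|t|\le T .
\end{equation}
Here $K$ depends only on $T$ and on bounds for the energies and the $Y$ norms of the data.
\end{enumerate}
\end{theorem}

\section{Multilinear expansions and the normal form}\label{s:nf}

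We write \eqref{WW} as
\[
(\partial_t+i\Lambda)U=N:=F^1+i\Lambda F^2,
\]
where
\[
F^1=(G(\eta)-|D|)\psi,\qquad F^2=-\frac12|\nabla\psi|^2+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)} .
\]
The letter $Z$ stands for either $\nabla\eta$ or $\nabla\psi$.

\subsection{The expansion}
\begin{lemma}\label{l:exp}
For $i=1,2$ we have $F^i=\sum_{j\ge2}F^i_j$ when $\|\nabla\eta\|_\infty$ is small. Here $F^i_j$ is a $j$-linear operator, evaluated on $i$ entries $\nabla\psi$ and $j-i$ entries $\nabla\eta$. The Fourier support of its output lies in the closed sum of the Fourier supports of its entries. Moreover,
\begin{equation}\label{Holder}
\|F^i_j(f_1,\dots,f_j)\|_r\le C^j\prod_l\|f_l\|_{r_l},\qquad\frac1r=\sum_l\frac1{r_l}<1,
\end{equation}
provided that $r_l<\infty$ in the $\nabla\psi$ slots. The constant $C$ depends only on $d$, $r$ and the exponents in these slots.
\end{lemma}

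\begin{proof}
Represent the velocity potential as a single layer potential with density $\rho$, normalized so that $\rho=|D|\psi$ when $\eta=0$. With $\omega=\eta(x)-\eta(y)$, the jump relations on Lipschitz graphs \cite{Kenig} give
\begin{align*}
\nabla\psi(x)&=-c_d\,\mathrm{p.v.}\!\int\frac{x-y+\omega\nabla\eta(x)}{(|x-y|^2+\omega^2)^{\frac{d+1}2}}\rho(y)\,dy,\\
G(\eta)\psi(x)&=\rho(x)-c_d\,\mathrm{p.v.}\!\int\frac{\omega-(x-y)\cdot\nabla\eta(x)}{(|x-y|^2+\omega^2)^{\frac{d+1}2}}\rho(y)\,dy .
\end{align*}
Write $\omega=(x-y)\cdot m_{x,y}\nabla\eta$, where $m_{x,y}$ is the mean over the segment $[x,y]$, and expand in powers of $\omega/|x-y|$. Up to a factor $\nabla\eta(x)$, the term of degree $k$ is a sum of at most $C^k$ operators
\[
\mathcal C[a_1,\dots,a_k]\rho=\mathrm{p.v.}\!\int\mathcal K(x-y)\prod_{l=1}^k(m_{x,y}a_l)\,\rho(y)\,dy .
\]
Here $\mathcal K$ is odd, smooth and homogeneous of degree $-d$, with Calder\'on--Zygmund norm at most $C^k$. By \cite[Theorem 1.1]{SSS}, for $1<r\le r_0<\infty$ and $1/r=\sum_{l=0}^k1/r_l$,
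\[
\|\mathcal C[a_1,\dots,a_k]\rho\|_r\le C(r,r_0)\|\mathcal K\|_{CZ}\,k^2\log^3(2+k)\,\|\rho\|_{r_0}\prod_{l=1}^k\|a_l\|_{r_l},
\]
with a constant which is locally uniform in $r,r_0$.

Apply $-|D|^{-1}\nabla\cdot$ to the first formula. We obtain $|D|\psi=(I+K_1)\rho$ and $G(\eta)\psi=(I+K_2)\rho$, where $K_1,K_2$ are series of terms of positive degree in $\nabla\eta$ which obey these bounds. Now expand $(I+K_2)(I+K_1)^{-1}|D|\psi$ in a Neumann series. Its part of degree $j$ is a sum of at most $C^j$ compositions, and this gives \eqref{Holder} for $F^1$. The bound for $F^2$ follows by taking products.

The support property holds for truncated kernels, since the operators are then superpositions of products of translates. It passes to the limit.
\end{proof}

Only finitely many exponents will be used, so one smallness condition on $\nabla\eta$ covers them all. For these exponents, $\nabla\psi\mapsto(G(\eta)\psi,V,B)$ is bounded in $L^r$. We write $N_j=F_j^1+i\Lambda F_j^2$. Since $L^{2d/(d+1)}\subset\dot H^{-1/2}$, we also have
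\begin{equation}\label{G-flat}
\|(G(\eta)-|D|)f\|_{\dot H^{-1/2}}\lesssim\min\{\|\nabla\eta\|_{2d}\|\nabla f\|_2,\ \|\nabla\eta\|_2\|\nabla f\|_{2d}\}.
\end{equation}

\begin{lemma}\label{l:good}
Let $U,U'$ lie in a bounded subset of $L^2$, with $\eta,\eta'$ small in $X$. Then
\begin{equation}\label{good1}
\|v_\lambda-v'_\lambda\|_2\lesssim_\lambda\|U-U'\|_2,\qquad \|v_\lambda-U_\lambda\|_2\lesssim_\lambda\|U\|_q .
\end{equation}
If also $\nabla\psi,\nabla\psi'$ are bounded in $L^2\cap L^\infty$, then
\begin{equation}\label{good2}
\|v-v'\|_2\lesssim\|(\eta-\eta',\psi-\psi')\|_{H^{3/4}} .
\end{equation}
\end{lemma}

\begin{proof}
Lemma~\ref{l:exp} and Bernstein's inequality give, for $m\in\{q,8d\}$,
\begin{gather*}
\|B^l_\mu\|_\infty\lesssim\mu^{\frac dm}\|\nabla\psi_{\le\mu}\|_m,\\
\|B^l_\mu-B'^{\,l}_\mu\|_2\lesssim\|\nabla(\psi-\psi')_{\le\mu}\|_2+\mu^{\frac dm}\|\nabla(\eta-\eta')_{\le\mu}\|_2\|\nabla\psi_{\le\mu}\|_m .
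\end{gather*}
Only $\mu\approx\lambda$ contributes to $\varphi_\lambda$ in \eqref{good}, so \eqref{good1} follows. For \eqref{good2} take $m=8d$ and use $\|S_\mu\eta\|_\infty\lesssim\min\{\mu,\mu^{-1}\}$. The contribution of frequency $\mu$ is then at most $\min\{\mu^{1/2},\mu^{-1/8}\}$ times the right side of \eqref{good2}.
\end{proof}

By \eqref{good1}, $\D_\epsilon$ is an open subset of a complete metric space, so it is a Baire space.

\subsection{Small solutions}
For a small solution we set $\ell(t)=\|U_{\le1}(t)\|_q$.

\begin{lemma}\label{l:basic}
Let $U$ be a small solution of size $\epsilon\ll1$.
\begin{enumerate}[label=(\alph*)]
\item For all dyadic $\nu$,
\begin{equation}\label{ZL2}
\|Z_\nu\|_2\lesssim\epsilon\nu^{-\frac d2}(\nu^{-\frac12}+1+\ell).
\end{equation}
\item The functions $V,B,\nabla\eta$ are bounded in $H^1\cap L^\infty$, and $U$ is bounded in $H^{3/2}$. The pair $(\partial_t\eta,\partial_t\psi)$ is bounded in $H^1$ and continuous in $H^{3/4}$. These bounds depend only on $\|U\|_{L^\infty L^2}$.
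\item The energy is conserved.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $\nabla\eta$ this is part of \eqref{small}. In $\nabla\psi=V+B\nabla\eta$, split $B$ at frequency $\nu/16$. This gives
\[
\|\nabla\psi_\nu\|_2\lesssim\epsilon\nu^{-\frac d2}(\nu^{-\frac12}+\|B\|_\infty).
\]
Here $\|B\|_\infty$ is finite, because $B\in L^2\cap\dot B^{s_c-1/2}_{2,1}$. We have $\|B_{>1}\|_\infty\lesssim\epsilon$. Since $B$ is linear in $\nabla\psi$, Bernstein's inequality gives
\[
\|B_{\le1}\|_\infty\lesssim\|\nabla\psi_{\le1}\|_q+\|\nabla\psi_{>1}\|_2\lesssim\ell+\epsilon(1+\|B\|_\infty).
\]
Hence $\|B\|_\infty\lesssim\ell+\epsilon$, and \eqref{ZL2} follows.

(b) By (a), $\nabla\psi$ is bounded in $L^2$, and so are $V$ and $B$. The bounds now follow from \eqref{small}, \eqref{WW} and \eqref{VB}, because $H^1\cap L^\infty$ is an algebra. By interpolation, $Z$ is continuous in $L^r$ for $2\le r<\infty$. By Lemma~\ref{l:exp} the time derivatives are then continuous in $L^2$, and hence in $H^{3/4}$.

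(c) Let $(\eta^M,\psi^M)=P_{\le M}(\eta,\psi)$. The Hamiltonian form of \eqref{WW} \cite{Zakharov} gives
\[
\frac d{dt}E(\eta^M,\psi^M)=\la G(\eta^M)\psi^M,\partial_t\psi^M\ra+\la\eta^M-F^2(\eta^M,\psi^M),\partial_t\eta^M\ra .
\]
As $M\to\infty$ we have $\nabla\eta^M\to\nabla\eta$ in $L^\infty$ and $\nabla\psi^M\to\nabla\psi$ in $L^2\cap L^4$. By Lemma~\ref{l:exp}, the right side converges boundedly to $\la\partial_t\eta,\partial_t\psi\ra-\la\partial_t\psi,\partial_t\eta\ra=0$.
\end{proof}

\subsection{The normal form}
\begin{lemma}\label{l:NF}
There is a symmetric, real bilinear Fourier multiplier $Q$ with the following properties. For every small solution, $W=U+Q(U,U)$ satisfies
\begin{equation}\label{W}
(\partial_t+i\Lambda)W_\lambda=P_\lambda\N,\qquad\N=N_{\ge3}+2Q(N,U).
\end{equation}
If $1<m_1,m_2<\infty$ and $1/r=1/m_1+1/m_2\le1$, then
\begin{align}
\|P_\lambda Q(f,g_{\le\lambda/16})\|_r&\lesssim\lambda\|\tilde P_\lambda f\|_{m_1}\|g_{\le\lambda/16}\|_{m_2},\label{Qa}\\
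\|P_\lambda Q(f,g_\nu)\|_r&\lesssim(\lambda\nu)^{\frac12}\|f_{\le32\nu}\|_{m_1}\|g_\nu\|_{m_2},\qquad\nu\ge\lambda/8 .\label{Qb}
\end{align}
\end{lemma}

\begin{proof}
The quadratic terms are \cite{CS}
\[
F_2^1=-|D|(\eta|D|\psi)-\nabla\cdot(\eta\nabla\psi),\qquad F_2^2=\tfrac12(|D|\psi)^2-\tfrac12|\nabla\psi|^2 .
\]
Write $U^+=U$, $U^-=\bar U$ and $\xi=\xi_1+\xi_2$. Then $N_2$ is a sum of bilinear multipliers acting on $(U^{\iota_1},U^{\iota_2})$. Their symbols $\mathfrak n$ are linear combinations of
\[
\frac{(|\xi|-|\xi_2|)^2-|\xi_1|^2}{|\xi_2|^{1/2}}\qquad\text{and}\qquad
\frac{|\xi|^{1/2}\big(|\xi|^2-(|\xi_1|-|\xi_2|)^2\big)}{|\xi_1|^{1/2}|\xi_2|^{1/2}} .
\]
Let $\zeta$ be the smallest of $\xi,\xi_1,\xi_2$, let $\zeta'$ be one of the other two, and use $(\zeta,\zeta')$ as variables. Say that a symbol has size $M$ if its derivatives $\partial_\zeta^\alpha\partial_{\zeta'}^\beta$ are $O(M|\zeta|^{-|\alpha|}|\zeta'|^{-|\beta|})$.

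The difference of the two larger moduli has size $|\zeta|$. The numerators above also equal $2(\xi\cdot\xi_2-|\xi||\xi_2|)$ and $2|\xi|^{1/2}(|\xi_1||\xi_2|+\xi_1\cdot\xi_2)$. Checking the three choices of $\zeta$ shows that $\mathfrak n$ has size $(|\xi||\zeta||\zeta'|)^{1/2}$.

The phase $\Phi=|\xi|^{1/2}-\iota_1|\xi_1|^{1/2}-\iota_2|\xi_2|^{1/2}$ satisfies $|\Phi|\gtrsim|\zeta|^{1/2}$, because
\[
\sqrt a+\sqrt b-\sqrt{a+b}\ge(2-\sqrt2)\sqrt a,\qquad 0<a\le b .
\]
If the two larger terms in $\Phi$ have opposite signs, then $\Phi$ has size $|\zeta|^{1/2}$. Otherwise it has size $|\zeta'|^{1/2}$, and $|\Phi|\gtrsim|\zeta'|^{1/2}$. In both cases $i\mathfrak n/\Phi$ has size $(|\xi||\zeta'|)^{1/2}$. We let $Q$ be the symmetrized sum of the multipliers with these symbols.

If $\nu\gg\lambda$, the symbol in \eqref{Qb} is smooth on the scales $\lambda$ in $\xi$ and $\nu$ in $\xi_2$. Its kernel has $L^1$ norm $O((\lambda\nu)^{1/2})$, which gives the bound. In the remaining cases one input lies in an annulus of size $\lambda$, and we expand the symbol in a Fourier series in that variable. The coefficients are Mikhlin multipliers in the other variable, of norm $O(\lambda)$ and rapidly decreasing. This proves \eqref{Qa} and \eqref{Qb}.

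In particular $P_\lambda Q$ is bounded from $H^{1/2}\times H^{1/2}$ to $L^2$. By Lemma~\ref{l:basic}(b), $U$ is Lipschitz in time in $H^{1/2}$, so we may differentiate $P_\lambda Q(U,U)$. The quadratic terms cancel by the choice of the symbol, and \eqref{W} follows.
\end{proof}

\section{Global Strichartz estimates}\label{s:str}

In this section $U$ is a small solution of size $\epsilon\ll1$. We work at frequency one and rescale at the end. The control function is
\[
h(t)=\ell(t)+\sum_{\nu>1}\nu^{-2\sigma}\|U_\nu(t)\|_q .
\]
It is bounded in time, by \eqref{ZL2} and Bernstein's inequality. Define
\[
\frac1{q_\theta}=\frac12-\frac\theta p,\qquad\frac1{r_\tau}=\frac32-\frac\tau p,\qquad\mathcal T=\Big\{\frac{41}{36},\frac{13}9,2\Big\}.
\]
Thus $q_0=2$ and $q_1=q$. Each $\tau\in\mathcal T$ satisfies $p/2<\tau<p$. Hence $1<r_\tau<2$, and $L^{p/\tau}_tL^{r_\tau}_x$ is dual to one of the spaces in \eqref{Str-lin}, with $a<\infty$.

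\subsection{Fixed time bounds}
\begin{lemma}\label{l:fixed}
At any time when $\ell\le1$ we can write $P_1\N=\sum_{\tau\in\mathcal T}\N^\tau$, where
\[
\|\N^\tau\|_{r_\tau}\lesssim\epsilon h^\tau .
\]
At such times we also have $\|P_1Q(U,U)\|_{L^2\cap L^q}\lesssim\epsilon h$.
\end{lemma}

\begin{proof}
Say that a function has \emph{type} $\theta$ if its $L^{q_\theta}$ norm is $O(\epsilon^{1-\theta}h^\theta)$. Three factors whose types add up to $\tau\le2$ give a bound $\epsilon h^\tau$ in $L^{r_\tau}$.

The functions $U_{\le1}$ and $Z_{\le1}$ have type $1$. For $\nu>1$, \eqref{ZL2} and the definition of $h$ give
\[
\|Z_\nu\|_2\lesssim\epsilon\nu^{-1},\quad\|U_\nu\|_2\lesssim\epsilon\nu^{-\frac32},\quad
\|Z_\nu\|_q\lesssim\nu^{\frac65}h,\quad\|U_\nu\|_q\le\nu^{\frac15}h .
\]
By interpolation,
\[
\|Z_\nu\|_{q_\theta}\lesssim\nu^{-1+\frac{11}5\theta}\epsilon^{1-\theta}h^\theta,\qquad
\nu\|U_\nu\|_{q_\theta}\lesssim\nu^{-\frac12+\frac{17}{10}\theta}\epsilon^{1-\theta}h^\theta .
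\]
The first bound is summable for $\theta\le4/9$, and the second for $\theta\le1/4$. Thus $Z=Z_{\le1}+Z_{>1}$ is a sum of functions of types $1$ and $4/9$. Using \eqref{ZL2} also for $\kappa<\nu\le1$, we obtain
\begin{equation}\label{high}
\|Z_{>\kappa}\|_{q_\theta}+\sum_{\nu>\kappa}\nu\|U_\nu\|_{q_\theta}\lesssim\kappa^{-C}\epsilon^{1-\theta}h^\theta,\qquad\theta\in\{0,\tfrac14\},\quad\kappa\le1 .
\end{equation}

We will use the following rule for a trilinear term with one factor as in \eqref{high} and two factors $Z$. Split each $Z$ as above. If both pieces have type $4/9$, take $\theta=1/4$ in \eqref{high}. Otherwise take $\theta=0$. The total type then lies in $\mathcal T$.

\emph{Step 1: the term $\tilde P_1N_{\ge3}$.} Consider $F^i_j$, and let $\kappa$ be dyadic with $\kappa\approx2^{-10}/j$. If all entries are replaced by $Z_{\le\kappa}$, the output is annihilated by $\tilde P_1$. By telescoping, $\tilde P_1F^i_j$ is therefore a sum of $j$ terms. In each of them one entry is $Z_{>\kappa}$, and the others are $Z$ or $Z_{\le\kappa}$.

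Since $j\ge3$ and $i\le2$, we can mark three entries which include $Z_{>\kappa}$ and all the $\nabla\psi$ entries. Apply the rule to the marked entries, and put the others in $L^\infty$. By \eqref{Holder}, the part of total type $\tau$ is bounded by $j^CC^j\epsilon^{j-3}\cdot\epsilon h^\tau$. This is summable in $j$. Hence $\tilde P_1N_{\ge3}$ has the required decomposition, and so does $P_1N_{\ge3}$.

\emph{Step 2: the terms $P_1Q(N,U_\nu)$ with $\nu\ge1/8$.} Mark two entries in each $F^i_j$, including all the $\nabla\psi$ entries, and split them. This writes $F^i$ as a sum of three terms, whose total types are $\theta'=2$, $13/9$ and $8/9$. Each has norm $O(\epsilon^{2-\theta'}h^{\theta'})$ in $L^m$, where $1/m=1-\theta'/p\in(0,1)$. Passing from $F^i$ to $N_{\le32\nu}$ costs a factor $\nu^{1/2}$, and \eqref{Qb} costs another. The remaining factor is $\sum_\nu\nu\|U_\nu\|_{q_\theta}$, so the rule applies.

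\emph{Step 3: the term $P_1Q(N,U_{\le1/16})$.} We use \eqref{Qa}. In $\tilde P_1N_2$ one entry may be taken to be $Z_{>\kappa}$ with $\kappa\approx1$, and we give it type $0$. The other entry has type $1$ or $4/9$, and $U_{\le1/16}$ has type $1$. The total type is $2$ or $13/9$.

For $\tilde P_1N_{\ge3}$ we use Step 1. Bernstein's inequality moves its part of type $\tau$ from $L^{r_\tau}$ to $L^m$, where $1/m=1/r_\tau-1/q$. We then use $\|U_{\le1/16}\|_q\lesssim\ell\le1$.

\emph{Step 4: the correction.} Let $1/r=1/2+1/q$. By \eqref{Qa} and \eqref{Qb},
\[
\|P_1Q(U,U)\|_r\lesssim\|\tilde P_1U\|_2\|U_{\le1/16}\|_q+\sum_{\nu\ge1/8}\nu^{\frac12}\|U_{\le32\nu}\|_q\|U_\nu\|_2
\lesssim\epsilon h\sum_{\nu\ge1/8}\nu^{\frac12+\frac15-\frac32}.
\]
Bernstein's inequality completes the proof.
\end{proof}

\subsection{Intervals with small control norm}
\begin{lemma}\label{l:local}
There is $\delta_0>0$, independent of $\epsilon$, with the following property. If $I$ is a bounded interval and $\|h\|_{L^p(I)}\le\delta_0$, then
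\[
\|U_1\|_{L^pL^q(I)}\lesssim\min\{\epsilon,\|U_1\|_{L^\infty L^2}\}+\epsilon\|h\|_{L^p(I)} .
\]
\end{lemma}

\begin{proof}
If $|I|\le1$, this follows from $\|U_1\|_q\lesssim\|U_1\|_2\lesssim\epsilon(1+h)$. Assume now that $|I|>1$.

We first show that $\ell\le1$ on $I$. When $\ell\le1$, the function $\nabla\psi$ has norm $O(\ell+\epsilon)$ in $L^q+L^2$, by \eqref{ZL2}. The same is then true of $G(\eta)\psi$ and of $F^1$. Also $|F^2|\lesssim|\nabla\psi|^2+|G(\eta)\psi|^2$. The equation for $U_{\le1}$ and Bernstein's inequality give
\[
|\ell'|\lesssim\ell+\epsilon\qquad\text{as long as }\ell\le1 .
\]
Each unit subinterval of $I$ contains a time when $\ell\le\delta_0$. By Gronwall's inequality, $\ell\le C(\delta_0+\epsilon)\le1$ on $I$.

Choose $t_0\in I$ with $h(t_0)\le\|h\|_{L^p(I)}$. Apply the Strichartz estimates to \eqref{W}, starting at $t_0$. By Lemma~\ref{l:fixed},
\[
\|W_1\|_{L^pL^q(I)}\lesssim\|U_1(t_0)\|_2+\epsilon h(t_0)+\epsilon\sum_{\tau\in\mathcal T}\|h\|^\tau_{L^p(I)} .
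\]
The same lemma gives $\|U_1-W_1\|_{L^pL^q(I)}\lesssim\epsilon\|h\|_{L^p(I)}$. Since $\tau>1$ and $\|U_1(t_0)\|_2\lesssim\epsilon$, the claim follows.
\end{proof}

\subsection{Proof of \eqref{Str-main}}
For a bounded interval $J$ set
\[
S(U;J)=\sup_\nu\nu^{-\sigma}\|U_\nu\|_{L^pL^q(J)} .
\]
Bernstein's inequality and \eqref{ZL2} show that this is finite, and that the right side of \eqref{Str-main} is finite. Summing two geometric series gives
\begin{equation}\label{hS}
\|h\|_{L^p(J)}\lesssim S(U;J).
\end{equation}

Divide $J$ into $M+1$ intervals, such that $\|h\|_{L^p}=\delta_0$ on the first $M$ and $\|h\|_{L^p}\le\delta_0$ on the last. Then $M^{1/p}\le\delta_0^{-1}\|h\|_{L^p(J)}$. By Lemma~\ref{l:local}, each of the first $M$ intervals contributes $O(\epsilon)$ to the norm of $U_1$. Adding $p$-th powers, we get
\[
\|U_1\|_{L^pL^q(J)}\lesssim\|U_1\|_{L^\infty L^2}+\epsilon S(U;J).
\]

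For dyadic $\lambda$, the rescaled function $U^{(\lambda)}$ is again a small solution of size $\epsilon$. Set $\gamma=1+\frac1{2p}+\frac dq+\sigma=s_c-s_0$. Then
\begin{gather*}
\|U_1^{(\lambda)}\|_{L^pL^q(\lambda^{1/2}J)}=\lambda^{\gamma-\sigma}\|U_\lambda\|_{L^pL^q(J)},\qquad
S(U^{(\lambda)};\lambda^{\frac12}J)=\lambda^\gamma S(U;J),\\
\|U_1^{(\lambda)}\|_{L^\infty L^2}=\lambda^{s_c}\|U_\lambda\|_{L^\infty L^2}.
\end{gather*}
Applying the previous bound to $U^{(\lambda)}$ therefore gives
\[
\lambda^{-\sigma}\|U_\lambda\|_{L^pL^q(J)}\lesssim\lambda^{s_0}\|U_\lambda\|_{L^\infty L^2}+\epsilon S(U;J).
\]
Take the supremum over $\lambda$, absorb the last term, and let $J$ increase to $\R$. \qed

\section{Scattering}\label{s:scat}

We now finish the proof of Theorem~\ref{t:Str}, considering only $t\to+\infty$. Call a small solution of size $\epsilon$ \emph{normalized} if $\|U\|_{L^\infty L^2}\le\epsilon$. This can always be arranged by scaling. For a normalized solution $\ell\lesssim\epsilon$, and \eqref{ZL2}, \eqref{Str-main} and \eqref{hS} give
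\begin{equation}\label{norm}
\|U_\nu\|_2\lesssim\epsilon\min\{1,\nu^{-\frac{d+1}2}\},\qquad\|h\|_{L^p(\R)}\lesssim\epsilon .
\end{equation}

Each $\|U_\nu(t)\|_q$ is uniformly continuous and lies in $L^p(\R)$, so it tends to zero. By \eqref{norm} and dominated convergence,
\begin{equation}\label{decay}
\|U(t)\|_q\to0\qquad(t\to\infty).
\end{equation}

The low frequencies are now bounded in $L^2$, so by interpolation they have every type $\theta\in[0,1]$. Hence $Z$ has types $4/9$ and $1/4$, and
\[
\|U\|_{q_{1/4}}+\sum_\nu(\nu^{\frac12}+\nu)\|U_\nu\|_{q_{1/4}}\lesssim h^{\frac14}.
\]
Set $\tau=41/36$. In each term of $\N$, give two factors $Z$ the type $4/9$ and the third factor the type $1/4$. Then \eqref{Holder}, \eqref{Qa} and \eqref{Qb} give, for every $\lambda$,
\begin{equation}\label{crude}
\|P_\lambda\N\|_{r_\tau}\lesssim(1+\lambda)^2h^\tau,\qquad
\|P_\lambda Q(U,U)\|_{9/5}\lesssim(\lambda^{\frac12}+\lambda)\|U\|_q .
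\end{equation}
For the second bound we used $5/9=1/2+1/q$.

We combine \eqref{crude} with \eqref{W} and the dual of \eqref{Str-lin}. Since $\tau<p$, there is $c>0$ such that, for $t<t'$,
\[
\|e^{it\Lambda}U_\lambda(t)-e^{it'\Lambda}U_\lambda(t')\|_2\lesssim\lambda^c(1+\lambda)^C\big(\|h\|^\tau_{L^p(t,\infty)}+\|U(t)\|_q+\|U(t')\|_q\big).
\]
The right side is summable over $\lambda\le M$, and the sum tends to zero as $t,t'\to\infty$. By \eqref{norm}, the frequencies above $M$ contribute $O(M^{-3/2})$. Thus $e^{it\Lambda}U(t)$ converges in $L^2$ to some $U_+$.

Finally, $\eta$ is bounded in $H^{s_c}$, so \eqref{decay} and interpolation give $\|\nabla\eta(t)\|_{2d}\to0$. By \eqref{G-flat}, $2E-\|U(t)\|_2^2=\la\psi,F^1\ra\to0$. Since the energy is conserved, $\|U_+\|_2^2=2E$. \qed

\medskip
We will also need a form of scattering which is uniform in the solution. Call $f$ a \emph{test wave} if $\hat f\in C_c^\infty(\R^d\setminus\{0\})$.

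\begin{lemma}\label{l:weak}
For each test wave $f$ we have $\la e^{it\Lambda}U(t)-U_+,f\ra\to0$ as $t\to\infty$, uniformly over all normalized small solutions.
\end{lemma}

\begin{proof}
By \eqref{W}, this quantity equals
\[
-\la Q(U,U)(t),e^{-it\Lambda}f\ra-\int_t^\infty\la\N(t'),e^{-it'\Lambda}f\ra\,dt' .
\]
By \eqref{norm} and \eqref{crude}, it is at most a constant depending on $f$ times
\[
\|e^{-it\Lambda}f\|_{9/4}+\|e^{-it'\Lambda}f\|_{L^{(p/\tau)'}_{t'}((t,\infty);L^{r_\tau'})} .
\]
Both terms tend to zero, and neither depends on $U$.
\end{proof}

\section{Global solutions at the scaling regularity}\label{s:rough}

From now on $\epsilon$ is much smaller than both $\epsilon_0$ and the threshold in Theorem~\ref{t:Str}. By \eqref{env}, regular solutions with data in $\D_\epsilon$ are small solutions of size $O(\epsilon)$.

\subsection{Compactness}
\begin{proposition}\label{p:compact}
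Let $U^k$ be small solutions of size $O(\epsilon)$ with bounded energies. Along a subsequence there is a small solution $U$ such that $U^k(t_k)\rightharpoonup U(t)$ in $L^2$ whenever $t_k\to t$, and $U^k_\pm\rightharpoonup U_\pm$. If moreover $E(U^k)\to E(U)$, then
\[
\sup_{t\in\R}\|U^k(t)-U(t)\|_2\to0 .
\]
\end{proposition}

\begin{proof}
After one rescaling all the $U^k$ are normalized. By Lemma~\ref{l:basic}(b) they are bounded in $H^{3/2}$ and uniformly Lipschitz in $H^{1/2}$. This gives the weak limit $U$.

At each time, $V^k,B^k,\nabla\eta^k$ are bounded in $H^1\cap L^\infty$, so they are precompact in $L^2_{loc}$. In particular $\nabla\eta^k\to\nabla\eta$ in $L^2_{loc}$. By \eqref{G-conv} and symmetry, $G(\eta^k)\psi^k\rightharpoonup G(\eta)\psi$. Then \eqref{VB} identifies the limits of $V^k,B^k$ with $V,B$. Hence $U$ solves \eqref{WW} and inherits \eqref{small}. Lemma~\ref{l:weak} gives $U^k_\pm\rightharpoonup U_\pm$.

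Assume now that the energies converge. It suffices to show that $\|U^k(t_k)-U(t_k)\|_2\to0$ along any subsequence on which $t_k$ has a limit in $[-\infty,\infty]$. Evaluate $U^k$ at $t_k$, and write $G_k=G(\eta^k(t_k))$. For $g=\eta_g+i\Lambda\psi_g\in L^2$, the coercivity of $G_k$ gives
\begin{equation}\label{rel}
\|U^k-g\|_2^2\lesssim2E(U^k)-2\la\eta^k,\eta_g\ra-2\la\psi^k,G_k\psi_g\ra+\|\eta_g\|_2^2+\la\psi_g,G_k\psi_g\ra .
\end{equation}

If $t_k\to t\in\R$, take $g=U(t)$. By \eqref{G-conv}, the right side tends to $2E(U)-4E(U)+2E(U)=0$.

If $t_k\to+\infty$, take $g=e^{-it_k\Lambda}f$ with $f$ a test wave. Then $\|\nabla\psi_g\|_{2d}\to0$, so by \eqref{G-flat} we may replace $G_k\psi_g$ by $|D|\psi_g$. By Lemma~\ref{l:weak} and the identity $2E(U)=\|U_+\|_2^2$, the right side of \eqref{rel} tends to
\[
\|U_+\|_2^2-2\Re\la U_+,f\ra+\|f\|_2^2=\|U_+-f\|_2^2 .
\]
Also $\|U(t_k)-g\|_2\to\|U_+-f\|_2$. We conclude by letting $f\to U_+$. The case $t_k\to-\infty$ is the same.
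\end{proof}

By this proposition and continuity of the envelope, an admissible solution with datum in $\D_\epsilon$ is a small solution and satisfies \eqref{env}.

\begin{corollary}\label{c:compact}
Let $U^k$ be admissible solutions with $U^k(0)\to U_0$ in $\D_\epsilon$. Then a subsequence converges in $\sup_t\dist$ to an admissible solution with datum $U_0$.
\end{corollary}

\begin{proof}
By \eqref{G-conv} the energies converge to $E(U_0)$. Hence a subsequence converges in $L^2$, uniformly in time. By \eqref{good1}, so does each $v^k_\lambda$. The envelopes $c[v^k(0)]$ converge in $\ell^1$, so by \eqref{env} the tails in $X$ are uniformly small. This gives convergence in $\sup_t\dist$. A limit of admissible solutions is admissible.
\end{proof}

\subsection{Approximation of the data}
The computation in the next lemma is that of \cite[Lemma 19.1]{IPT}. We include it because it is stated there for more regular data.

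\begin{lemma}\label{l:dense}
If $U_0\in\D_\epsilon$, then the regular data $P_{\le k}U_0$ converge to $U_0$ in $\D_\epsilon$.
\end{lemma}

\begin{proof}
Let $v^{[k]}$ be the good variable of $P_{\le k}U_0$. The truncation does not change $B^l_\mu$ for $\mu\lesssim k$. Hence
\[
v^{[k]}-P_{\le k}v_0=i\Lambda\int_{\mu\approx k}[P_{\le k},B^l_\mu]S_\mu\eta_0\,\frac{d\mu}\mu .
\]
This is localized at frequency $k$, and the usual commutator bound gives
\begin{equation}\label{comm}
\|v^{[k]}-P_{\le k}v_0\|_X\lesssim b_k\sum_{\nu\approx k}\nu^{s_c}\|P_\nu\eta_0\|_2,\qquad b_k=k^{-\frac12}\sup_{\mu\approx k}\|\nabla B^l_\mu\|_\infty .
\end{equation}

We claim that $b_k\lesssim\epsilon$ and $\|v^{[k]}\|_X\le2\epsilon$ for all $k$. By \eqref{comm}, the first bound implies the second. For small $k$ the first holds, since $b_k\lesssim k^{1+d/2}\|U_0\|_2$. For $\mu\approx k$, the coefficient $B^l_\mu$ is a projection of the vertical velocity of the datum $P_{\le\kappa_1\mu}U_0$, and $\kappa_1\mu\le k/2$. If the claim holds up to $k/2$, then \eqref{env} at time zero applies to this datum and gives $b_k\lesssim\epsilon$. The claim follows by induction. The right side of \eqref{comm} then tends to zero as $k\to\infty$.
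\end{proof}

Together with Corollary~\ref{c:compact}, this shows that the solutions $\mathcal S(t)U_0$ of Theorem~\ref{t:quoted}(ii) are admissible.

\subsection{Proof of Theorem~\ref{t:main}}
Part (a) follows from Lemma~\ref{l:dense} and Corollary~\ref{c:compact}.

For (b), the bound and the continuity of $v$ in $X$ follow from \eqref{env} and \eqref{good1}. Theorem~\ref{t:Str} gives scattering in $L^2$ and the energy identity. By \eqref{good1} and \eqref{decay}, $e^{it\Lambda}v_\lambda(t)\to P_\lambda U_\pm$ in $L^2$ for each $\lambda$. Now \eqref{env} and dominated convergence give convergence in $X$. They also give convergence in $\dot H^s$ if $v_0\in\dot H^s$.

For (c), choose test waves $f_k\to U_+$ in $L^2\cap X$. Fix $k$, and regard $e^{-it\Lambda}f_k$ as a datum. It tends to zero in $L^q$ as $t\to\infty$, and its good variable is supported in a fixed annulus in frequency. By \eqref{good1} and \eqref{G-flat}, we can choose $t_k\ge k$ such that at $t=t_k$:
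\begin{itemize}
\item its good variable is within $1/k$ of $e^{-it_k\Lambda}f_k$ in $X$;
\item its energy is within $1/k$ of $\frac12\|f_k\|_2^2$.
\end{itemize}
Let $U^k$ be the regular solution with this datum at time $t_k$, and let $U$ be a limit as in Proposition~\ref{p:compact}. By Lemma~\ref{l:weak}, the scattering states of $U^k$ converge weakly to the given $U_+$. Thus $U$ scatters to $U_+$, and
\[
2E(U)=\|U_+\|_2^2=\lim2E(U^k).
\]
Therefore $U^k\to U$ in $L^2$, uniformly in time. The envelopes $c[v^k(t_k)]$ converge to $c[U_+]$ in $\ell^1$. As in Corollary~\ref{c:compact}, the convergence holds in $\sup_t\dist$, so $U$ is admissible. \qed

\subsection{Proof of Theorem~\ref{t:generic}}
We begin with (b). Let $U$ be a small solution with $v$ bounded in $Y$ and small in $X$. For fixed $t$, compare the two small solutions
\[
a\mapsto U(t+a),\qquad a\mapsto\mathcal S(a)U(t).
\]
They agree at $a=0$, and so do their time derivatives. By Lemma~\ref{l:basic}(b), the difference of their pairs $(\eta,\psi)$ in $H^{3/4}$ is $O(a)$ uniformly in $t$, and $o(a)$ for each $t$. By \eqref{good2}, the same holds for the difference of their good variables in $L^2$.

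Fix $T$, and let $g(t)$ be the good variable of $\mathcal S(T-t)U(t)$. Apply \eqref{Lip} to the data $U(t+a)$ and $\mathcal S(a)U(t)$, over the time $T-t-a$. This shows that $g$ is Lipschitz in $L^2$ with zero derivative. Hence $g(T)=g(0)$. Taking real parts, $U(T)$ and $\mathcal S(T)U_0$ have the same surface $\eta$ for all $T$. Since $\partial_t\eta=G(\eta)\psi$ determines $\psi$, they coincide. This proves (b).

For (a), let $\mathcal A(U_0,r)$ be the set of admissible solutions with data within distance $r$ of $U_0$. Using the metric $\sup_t\dist$, define
\[
\operatorname{osc}(U_0)=\lim_{r\to0}\operatorname{diam}\mathcal A(U_0,r),\qquad\mathcal R=\{\operatorname{osc}=0\}.
\]
The sets $\{\operatorname{osc}<1/m\}$ are open, so $\mathcal R$ is a $G_\delta$ set. By Corollary~\ref{c:compact}, $U_0\in\mathcal R$ exactly when its admissible solution is unique.

If $v_0\in Y$, then by \eqref{env} every admissible solution is bounded in $Y$, so by (b) it is unique. Thus $\mathcal R$ contains these data, and it is dense by Lemma~\ref{l:dense}. The uniform convergence in (a) is the definition of $\mathcal R$. The convergence of the scattering states follows by letting $t\to\pm\infty$ in Theorem~\ref{t:main}(b). \qed

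\end{document}
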